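\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Kel}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\diw}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\inner}[2]{\left\langle #1,#2\right\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
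\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Depth-Dependent Stability]{Depth-Dependent Stability in Calder\'on's Problem by Statistical Multiresolution: Sharp Rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how accurately a conductivity can be recovered at a given depth from noisy boundary data. Consider conductivities of H\"older smoothness $\alpha>3d+6$ on a smooth domain in $\R^d$, $d\ge2$. An error $\delta$ in the Dirichlet-to-Neumann map leaves an uncertainty of exact order $\delta+(\rho/\log(e+\rho^\alpha/\delta))^\alpha$ at distance $\rho$ from the boundary. For these classes this proves, in sharp form and for the full nonlinear problem, the conjecture that stability improves towards the boundary.

The estimate comes out of the analysis of a statistical multiresolution estimator. Under white noise of level $\sigma$, this estimator attains the pointwise minimax rate simultaneously at all depths outside a thin boundary layer. It also attains the minimax rate in the supremum norm, which is $(\log(1/\sigma))^{-\alpha}$.
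\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Calder\'on's problem \cite{Cal} asks for the conductivity $\gamma>0$ in the equation
\begin{equation}\label{eq:cond}
\diw(\gamma\nabla u)=0\quad\text{in }\Omega\subset\R^d,
\end{equation}
given the Dirichlet-to-Neumann map $\Lambda_\gamma:u|_{\partial\Omega}\mapsto\gamma\partial_\nu u|_{\partial\Omega}$. It is the mathematical model of electrical impedance tomography. Suppose that $\Lambda_\gamma$ is known up to an error $\delta$ in the norm $\norm{\cdot}_*$ of operators $H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$. Then the boundary values of a smooth $\gamma$ are determined up to $O(\delta)$ \cite{SU88,A90}. In the interior one obtains only a negative power of $\log(1/\delta)$ \cite{A88}, and a logarithm cannot be avoided \cite{Man}. It is conjectured that stability is better near the boundary and deteriorates gradually with depth (see the discussion of stability in \cite{Uhl}).

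The same question arises for random errors. Following Abraham and Nickl \cite{AN}, suppose that the true conductivity is $\gamma^\dagger$ and that for real $g_1,g_2\in H^{1/2}(\partial\Omega)$ we observe
\begin{equation}\label{eq:model}
Y(g_1,g_2)=\inner{\Lambda_{\gamma^\dagger}g_1}{g_2}+\sigma\eps(g_1\otimes g_2),
\end{equation}
where $\eps$ is Gaussian white noise on $L^2(\partial\Omega\times\partial\Omega)$. In \cite{AN} the minimax rate in the supremum norm is enclosed between two powers of $\log(1/\sigma)$, and the exponent is left open.

We mention only the work closest to these questions. Uniqueness is due to Sylvester and Uhlmann \cite{SU87} for $d\ge3$ and to Nachman \cite{N96} for $d=2$. Global logarithmic estimates whose exponents grow with the smoothness were proved in \cite{Nov,IN,San}. They do not distinguish between depths. Dependence on depth has been established for a linearised inclusion problem \cite{NUW} and for the detection of inclusions in a known homogeneous background \cite{AS,GH}. We know of no estimate of this kind for two general conductivities.

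Our starting point is the method of Frick, Marnitz and Munk \cite{FMM} for linear inverse problems. Transferred to \eqref{eq:model}, it defines an estimator $\hat\gamma$ as a solution of
\begin{equation}\label{eq:opt}
\inf_\gamma J(\gamma)\quad\text{subject to}\quad T\bigl(\sigma^{-1}(Y-\Lambda_\gamma)\bigr)\le q.
\end{equation}
Here $J$ measures smoothness and $T$ is a maximum of calibrated tests of the residual at all positions and scales. We use three features of this method. The truth is feasible with high probability, so $\hat\gamma$ is as smooth as $\gamma^\dagger$. The maximum controls the residual locally. Finally, this control passes to every source element that has summable coefficients in the dictionary of tests.

The main task is therefore to find local source elements for the evaluation of $\gamma$ at a point. Once they are available, they also answer the deterministic question. Let $\Gamma$ be a H\"older ball of smoothness $\alpha$, let $\rho(x)$ be the distance from $x$ to $\partial\Omega$, and put
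\begin{equation}\label{eq:omega}
\omega(\rho,\delta)=\delta+\left(\frac{\rho}{\log(e+\rho^\alpha/\delta)}\right)^{\alpha}.
\end{equation}
We prove that, uniformly in $x\in\overline\Omega$ and $0<\delta\le1$,
\begin{equation}\label{eq:main}
\sup\bigl\{|\gamma_1(x)-\gamma_2(x)|:\gamma_1,\gamma_2\in\Gamma,\ \norm{\Lambda_{\gamma_1}-\Lambda_{\gamma_2}}_*\le\delta\bigr\}\asymp\omega(\rho(x),\delta).
\end{equation}

\begin{example}
In the layer $\rho\le\delta^{1/\alpha}$ the right-hand side of \eqref{eq:main} is of order $\delta$, so Lipschitz stability persists there. At depth $\rho=\delta^t$ with $0<t<1/\alpha$ it is of order $\delta^{t\alpha}(\log(1/\delta))^{-\alpha}$, which is a H\"older modulus. At a fixed depth it is of order $(\log(1/\delta))^{-\alpha}$. In the last two cases the smallest detail that can be resolved has diameter of order $\rho/\log(1/\delta)$.
\end{example}

Several tools in the proof are borrowed. Products of harmonic exponentials go back to \cite{Cal}, and their correction to exact solutions to \cite{SU87}. The inverted linear phase that we use is one of the limiting Carleman weights classified in \cite{DKSU}. Solutions with a singularity just outside $\Omega$ were used for boundary determination in \cite{A90}, and the Kelvin transform was applied to depth dependence in \cite{GH}. In the plane we need Bukhgeim's solutions \cite{Buk}. Our lower bound is a real-valued variant of an example with complex potentials in \cite{Man}. The new step is the construction of exponential solutions that live at the scale $\rho$ and decay to high order away from it, uniformly in $\rho$ and in the frequency.

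Section \ref{defs} fixes the notation. In Section \ref{gen} we define the estimator and state the local stability theorem together with the resulting rates. Section \ref{appl} contains the lower bounds, the proof of \eqref{eq:main} and the minimax results. The special solutions are constructed in Appendix \ref{app:sol}. The remaining proofs are in Appendix \ref{app:proofs}.

\section{Basic Definitions}\label{defs}

The following assumptions are in force everywhere below.

\begin{assumption}\label{ass}
\begin{enumerate}[(i)]
\item $\Omega\subset\R^d$, $d\ge2$, is a bounded domain with $C^\infty$ boundary.
\item The numbers $\alpha>3d+6$ and $M\ge2$ are fixed. For positive $\gamma$ we set
\[
J(\gamma)=\max\bigl(\norm{\gamma}_{C^\alpha(\overline\Omega)},\norm{1/\gamma}_\infty\bigr),\qquad\Gamma=\{\gamma:J(\gamma)\le M\}.
\]
For integer $\alpha$, the space $C^\alpha$ is understood as $C^{\alpha-1,1}$.
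\end{enumerate}
\end{assumption}

Constants $c,C$, and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $\Omega$, $\alpha$ and $M$ unless stated otherwise. Dot products and pairings are bilinear, also for complex arguments. We identify $\Lambda_\gamma$ with its bilinear form and write $\rho=\rho(x)$ when $x$ is clear. We use the following standard facts.
\begin{itemize}
\item The set $\Gamma$ is compact in $C(\overline\Omega)$ and $J$ is lower semi-continuous on it. For fixed boundary data, the solution of \eqref{eq:cond} in $H^1(\Omega)$ depends continuously on $\gamma\in\Gamma$.
\item By extending $\log\gamma$, we extend each $\gamma\in\Gamma$ to $\R^d$ so that $\gamma=1$ outside a fixed ball, $\norm{\gamma}_{C^\alpha}\lesssim1$ and $\gamma\gtrsim1$. A function $u=\gamma^{-1/2}v$ solves \eqref{eq:cond} if and only if $(\Delta-V)v=0$, where $V=\gamma^{-1/2}\Delta\gamma^{1/2}$. The potential $V$ has compact support and is bounded in $C^n(\R^d)$, where
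\begin{equation}\label{eq:n}
n=\lceil\alpha\rceil-3,\qquad n\ge3d+4,\qquad 2n-\alpha\ge1.
\end{equation}
\item If $u_j$ solves \eqref{eq:cond} with $\gamma=\gamma_j$, then Alessandrini's identity holds:
\begin{equation}\label{eq:ale}
\inner{(\Lambda_{\gamma_1}-\Lambda_{\gamma_2})u_1}{u_2}=\int_\Omega(\gamma_1-\gamma_2)\nabla u_1\cdot\nabla u_2.
\end{equation}
\item The map $\gamma\mapsto\Lambda_\gamma$ is injective on positive conductivities of class $C^2(\overline\Omega)$ \cite{SU87,N88,N96}.
\end{itemize}

We now localise the size of a residual at a point $x$ and at the scale given by its depth.

\begin{definition}\label{def:local}
Let $x\in\Omega$. For complex $v\in C^d(\R^d)$ put
\[
\norm{v}_x=\rho^{(d-2)/2}\max_{|\beta|\le d}\ \sup_{x'\in\R^d}\rho^{|\beta|}|\partial^\beta v(x')|\left(1+\frac{|x'-x|}{\rho}\right)^{d+1}.
\]
The \emph{local discrepancy} of a bounded bilinear form $B$ on $H^{1/2}(\partial\Omega)$ is
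\[
\delta_x(B)=\sup\bigl\{|B(v_1|_{\partial\Omega},v_2|_{\partial\Omega})|:\norm{v_1}_x\le1,\ \norm{v_2}_x\le1\bigr\}.
\]
For a bounded function $w$ on $\Omega$ put
\[
[w]_x=\sup_{x'\in\Omega}|w(x')|\left(1+\frac{|x'-x|}{\rho}\right)^{-\alpha}.
\]
\end{definition}

\begin{remark}
Direct integration gives $\norm{v}_{H^1(\Omega)}\lesssim\norm{v}_x$. Hence
\begin{equation}\label{eq:opnorm}
\delta_x(B)\lesssim\norm{B}_*\quad\text{for all }x\in\Omega.
\end{equation}
A stability estimate in terms of $\delta_x$ is therefore stronger than one in terms of $\norm{\cdot}_*$. The stronger form is the one suited to \eqref{eq:model}, because $\norm{\eps}_*=\infty$ almost surely.
\end{remark}

\section{A Multiresolution Scheme for Estimation}\label{gen}

We first show that the constraint in \eqref{eq:opt} controls all local discrepancies at once. We then convert local discrepancies into pointwise errors.

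\subsection{The MR-Statistic and the Estimator}

Fix an orthonormal basis of $L^2(\R^d)$ consisting of compactly supported $C^1$ wavelets whose mother wavelets annihilate polynomials of degree less than $d$ \cite{Dau}. The scaling functions are counted at level $0$. We denote the elements by $\psi_\mu$, rescale them to the form $\psi(2^j\cdot-k)$, and write $|\mu|=j$ for the level. We retain only those with non-zero trace on $\partial\Omega$. There are $O(2^{j(d-1)})$ of them at level $j$, and
\[
\norm{\psi_\mu}:=\norm{\psi_\mu}_{L^2(\partial\Omega)}\lesssim2^{-|\mu|(d-1)/2}.
\]

\begin{definition}
The \emph{multiresolution statistic} of a bilinear form $B$ is
\[
T(B)=\sup_{\mu,\nu}\left(\frac{|B(\psi_\mu,\psi_\nu)|}{\norm{\psi_\mu}\norm{\psi_\nu}}-\sqrt{2d(|\mu|+|\nu|)}\right).
\]
For $q\ge1$, any solution $\hat\gamma$ of \eqref{eq:opt} is a \emph{statistical multiresolution estimator (SMRE)}.
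\end{definition}

The additive calibration by scale is of the type introduced in \cite{DS} and used in \cite{FMM}. The estimator does not depend on $M$.

\begin{proposition}\label{prop:smre}
Let $\gamma^\dagger\in\Gamma$ and $q\ge1$. Then $\Prob(T(\eps)>q)\le Ce^{-q^2/2}$. On the event $\{T(\eps)\le q\}$ an SMRE exists, every SMRE $\hat\gamma$ lies in $\Gamma$, and
\[
\delta_x(\Lambda_{\hat\gamma}-\Lambda_{\gamma^\dagger})\lesssim q\sigma\rho\sqrt{\log(e+1/\rho)}\quad\text{for all }x\in\Omega.
\]
\end{proposition}

\subsection{Local Stability and Convergence Rates}

The next inequality takes the place of the source condition that is assumed in \cite{FMM}. Here it holds for all members of $\Gamma$.

\begin{proposition}\label{prop:source}
Let $\gamma_1,\gamma_2\in\Gamma$ and $w=\gamma_1-\gamma_2$. For all $x\in\Omega$ and $N\ge1$,
\begin{equation}\label{eq:source}
|w(x)|\le Ce^{CN}\delta_x(\Lambda_{\gamma_1}-\Lambda_{\gamma_2})+C\left(\frac\rho N\right)^\alpha+\frac12[w]_x.
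\end{equation}
\end{proposition}

\begin{remark}
The proof replaces $w(x)$ by an average over the length $\rho/N$, which causes the second term. The averaging kernel is then approximated by a superposition of products $\nabla u_1\cdot\nabla u_2$. By \eqref{eq:ale}, such a superposition is an approximate source element, and its size $e^{CN}$ gives the first term. The last term is the approximation error. The weight in $[w]_x$ has order $\alpha$ because the poorly determined deep part of $w$ must not spoil the estimate near the boundary.
\end{remark}

The last term in \eqref{eq:source} can be absorbed when the local discrepancies are controlled at all points simultaneously.

\begin{theorem}\label{thm:local}
Let $D:(0,\infty)\to(0,\infty)$ be non-decreasing with $D(t\rho)\le t^\alpha D(\rho)$ for $t\ge1$. Suppose that $\gamma_1,\gamma_2\in\Gamma$ satisfy $\delta_x(\Lambda_{\gamma_1}-\Lambda_{\gamma_2})\le D(\rho(x))$ for all $x\in\Omega$. Then
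\[
|\gamma_1(x)-\gamma_2(x)|\le C\,\omega\bigl(\rho(x),D(\rho(x))\bigr)\quad\text{for all }x\in\Omega.
\]
\end{theorem}

\begin{theorem}\label{thm:rates}
Let $\gamma^\dagger\in\Gamma$ and $q\ge1$. With probability at least $1-Ce^{-q^2/2}$, an SMRE exists and every SMRE satisfies
\[
|\hat\gamma(x)-\gamma^\dagger(x)|\le C\,\omega\Bigl(\rho,\ q\sigma\rho\sqrt{\log(e+1/\rho)}\Bigr)\quad\text{for all }x\in\Omega.
\]
\end{theorem}

\section{Applications and Examples}\label{appl}

We begin with a pair of conductivities that are hard to tell apart. It shows that the bounds of Section \ref{gen} are sharp, for deterministic errors in Section \ref{sec:det} and for white noise in Section \ref{sec:stat}.

\subsection{An Example: Two Rotated Conductivities}

Let $x\in\Omega$ and let $N\ge1$ be an integer. Translate the coordinates so that $x=(\rho/8)e_1$. Let $B$ and $B'$ be the balls about the origin with radii $\rho/2$ and $\rho/4$. Then $B\subset\Omega$ has distance at least $3\rho/8$ from $\partial\Omega$. Let $\vartheta$ be the polar angle in the first two coordinates. Fix a smooth function $\chi$ that does not depend on $\vartheta$, is supported in the open ball of radius $1/4$ away from $\{x_1'=x_2'=0\}$, and satisfies $\chi(e_1/8)=1$. Put
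\begin{equation}\label{eq:pair}
\gamma_\pm(x')=1\pm A\chi(x'/\rho)\cos(N\vartheta),\qquad A=c_0(\rho/N)^\alpha.
\end{equation}
For a sufficiently small constant $c_0$ we have $\gamma_\pm\in\Gamma$. Moreover, $\gamma_+(x)-\gamma_-(x)=2A$.

\begin{lemma}\label{lem:pair}
Let $\norm{\cdot}_{\mathrm{HS}}$ be the Hilbert--Schmidt norm on $L^2(\partial\Omega)$. Then
\[
\norm{\Lambda_{\gamma_+}-\Lambda_{\gamma_-}}_*\lesssim A2^{-N/2},\qquad\norm{\Lambda_{\gamma_+}-\Lambda_{\gamma_-}}_{\mathrm{HS}}\lesssim A2^{-N/2}\rho^{-1}.
\]
\end{lemma}

\begin{proof}
Let $U$ be $B$ or $\Omega$. If $u$ solves the $\gamma_\pm$-equation in $U$ and $H$ is harmonic with the same boundary values, the energy estimate gives
\begin{equation}\label{eq:energy}
\norm{\nabla(u-H)}_{L^2(U)}\lesssim A\norm{\nabla H}_{L^2(B')}.
\end{equation}
Let $E_\pm=\Lambda^B_{\gamma_\pm}-\Lambda^B_1$, where $\Lambda^B$ refers to the domain $B$. For harmonic $H,H'$ in $B$, \eqref{eq:ale} and \eqref{eq:energy} yield
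\[
|E_\pm(H,H')|\lesssim A\norm{\nabla H}_{L^2(B')}\norm{\nabla H'}_{L^2(B')}.
\]
Split $H=H_{\mathrm{lo}}+H_{\mathrm{hi}}$, where $H_{\mathrm{lo}}$ collects the spherical harmonics of degree less than $N/2$. By homogeneity and orthogonality, $\norm{\nabla H_{\mathrm{hi}}}_{L^2(B')}\le2^{-N/2}\norm{\nabla H}_{L^2(B)}$.

The low parts of $H$ and $H'$ are sums of modes proportional to $e^{im\vartheta}$ and $e^{im'\vartheta}$ with $|m|,|m'|<N/2$. Both conductivities are invariant under rotation by $2\pi/N$. Hence $E_\pm$ vanishes on such a pair of modes unless $m+m'=0$. In that case rotation by $\pi/N$, which exchanges $\gamma_+$ and $\gamma_-$, shows that $E_+$ and $E_-$ agree on the pair. Therefore
\[
|(E_+-E_-)(H,H')|\lesssim A2^{-N/2}\norm{\nabla H}_{L^2(B)}\norm{\nabla H'}_{L^2(B)}.
\]
Now let $u_\pm$ solve the $\gamma_\pm$-equation in $\Omega$ with data $g_\pm$, and let $Pg$ denote the harmonic extension of $g$ to $\Omega$. Applying \eqref{eq:ale} in $\Omega$ and in $B$, we see that $\inner{(\Lambda_{\gamma_+}-\Lambda_{\gamma_-})g_+}{g_-}$ is the value of $E_+-E_-$ on the traces $u_\pm|_{\partial B}$. Harmonic extension into $B$ does not increase the Dirichlet energy. With \eqref{eq:energy} we obtain
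\[
|\inner{(\Lambda_{\gamma_+}-\Lambda_{\gamma_-})g_+}{g_-}|\lesssim A2^{-N/2}\norm{\nabla Pg_+}_{L^2(B)}\norm{\nabla Pg_-}_{L^2(B)}.
\]
This gives the first bound. For the second, square and sum over $g_+$ and $g_-$ in a smooth orthonormal basis of $L^2(\partial\Omega)$. The gradient of the Poisson kernel at $(x',\bar x)\in\Omega\times\partial\Omega$ is $O(|x'-\bar x|^{-d})$, so
\[
\sum_g\norm{\nabla Pg}^2_{L^2(B)}\lesssim\int_B\int_{\partial\Omega}|x'-\bar x|^{-2d}\,d\bar x\,dx'\lesssim\rho^{-1}.\qedhere
\]
\end{proof}

Given $\delta>0$, choose $N=\lceil4\log(e+\rho^\alpha/\delta)\rceil$, so that $2^{-N/2}\le\delta\rho^{-\alpha}$. If $c_0$ is small enough, the pair \eqref{eq:pair} then satisfies
\begin{equation}\label{eq:lower}
\begin{gathered}
\norm{\Lambda_{\gamma_+}-\Lambda_{\gamma_-}}_*\le\delta,\qquad\norm{\Lambda_{\gamma_+}-\Lambda_{\gamma_-}}_{\mathrm{HS}}\le\delta/\rho,\\
\gamma_+(x)-\gamma_-(x)\gtrsim\left(\frac{\rho}{\log(e+\rho^\alpha/\delta)}\right)^\alpha.
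\end{gathered}
\end{equation}

\subsection{Depth-Dependent Stability}\label{sec:det}

\begin{corollary}\label{cor:det}
The relation \eqref{eq:main} holds uniformly in $x\in\overline\Omega$ and $0<\delta\le1$. In particular, the modulus of continuity of $\Lambda_\gamma\mapsto\gamma$ on $\Gamma$, from $\norm{\cdot}_*$ to the supremum norm, is of exact order $(\log(e+1/\delta))^{-\alpha}$.
\end{corollary}

\begin{proof}
The upper bound follows from \eqref{eq:opnorm} and Theorem \ref{thm:local} with $D\equiv C\delta$. It extends to $\partial\Omega$ by continuity. The constant conductivities $1$ and $1+c\delta$ give a lower bound of the order of the first term in \eqref{eq:omega}, and \eqref{eq:lower} gives the second term. Finally, $\sup_x\omega(\rho(x),\delta)\asymp(\log(e+1/\delta))^{-\alpha}$. For the upper bound here, distinguish the cases $\rho^\alpha\le\sqrt\delta$ and $\rho^\alpha>\sqrt\delta$. For the lower bound, take a fixed interior point.
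\end{proof}

\subsection{Minimax Rates under White Noise}\label{sec:stat}

For $0<\sigma\le1/3$ and $x\in\Omega$ define
\[
\eta_\sigma(x)=\left(\frac{\rho}{\log(e+\rho^{\alpha-1}/\sigma)}\right)^\alpha.
\]

\begin{corollary}\label{cor:stat}
\begin{enumerate}[(i)]
\item For every $x\in\Omega$ and every estimator $\tilde\gamma$ in the model \eqref{eq:model},
\[
\sup_{\gamma^\dagger\in\Gamma}\Prob\bigl(|\tilde\gamma(x)-\gamma^\dagger(x)|\ge c\,\eta_\sigma(x)\bigr)\ge\tfrac14.
\]
\item For each $q\ge1$ there is a constant $C_q$ with the following property. For every $\gamma^\dagger\in\Gamma$, with probability at least $1-Ce^{-q^2/2}$, every SMRE satisfies
\[
|\hat\gamma(x)-\gamma^\dagger(x)|\le C_q\,\eta_\sigma(x)\quad\text{for all $x$ with }\rho(x)^{\alpha-1}\ge\sigma\log(1/\sigma),
\]
as well as $\|\hat\gamma-\gamma^\dagger\|_\infty\le C_q(\log(1/\sigma))^{-\alpha}$.
\end{enumerate}
In particular, the minimax rate over $\Gamma$ in the supremum norm is $(\log(1/\sigma))^{-\alpha}$.
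\end{corollary}

\begin{proof}
(i) Use \eqref{eq:lower} with $\delta=\sigma\rho$. The two laws of $Y/\sigma$ are Gaussian shifts at distance at most $1$. Every test between them therefore errs, under one of them, with probability at least $\Prob(\mathcal N(0,1)>1/2)>1/4$.

(ii) Put $X=\rho^{\alpha-1}/\sigma$. In the stated range, $\log(e+1/\rho)\lesssim\log(1/\sigma)\le X$. The second argument of $\omega$ in Theorem \ref{thm:rates} is thus $O(q\rho^\alpha X^{-1/2})$, and $\omega(\rho,\rho^\alpha X^{-1/2})\lesssim\eta_\sigma(x)$. At every depth that argument is $O(q\sigma)$, which gives the bound in the supremum norm. Part (i) at a fixed interior point matches it.
\end{proof}

\begin{remark}
The results have the following limits. The condition $\alpha>3d+6$ comes from the asymptotic expansion in Appendix \ref{app:sol} and has not been optimised. The constants are not explicit, since two steps use compactness. We do not claim that Theorem \ref{thm:rates} is optimal in the layer $\rho^{\alpha-1}<\sigma\log(1/\sigma)$. The exponent in Corollary \ref{cor:stat} is that of H\"older balls, and we do not determine it for the Sobolev balls used in \cite{AN}. Finally, the constraint in \eqref{eq:opt} is not convex, and no algorithmic claim is made.
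\end{remark}

\appendix

\section{Source Elements: Localised Exponential Solutions}\label{app:sol}

We introduce coordinates adapted to a point $x\in\Omega$. Fix $\kappa\in(0,1]$ such that every boundary point has an exterior tangent ball of radius $\kappa\diam\Omega$. Put $r=\kappa\rho(x)$. Let $x^*$ be the centre of the exterior tangent ball of radius $r$ at a boundary point nearest to $x$. For a point $x'$ write
\[
x'=x^*+rOz,\qquad y=z/|z|^2,
\]
where the orthogonal matrix $O$ is chosen so that $x$ corresponds to $z_0=(1+1/\kappa)e_d$. The point $y_0=z_0/|z_0|^2$ does not depend on $x$. The image $\Omega_z$ of $\Omega$ lies in $\{1\le|z|\le C/r\}$, and $dy=|y|^{2d}dz$. We use the same letter for a function in all three coordinates.

The Kelvin transform is $\Kel U(z)=|y|^{d-2}U(y)$. With $V_r(z)=r^2V(x')$ and $\tilde V=|y|^{-4}V_r$, it satisfies
\begin{equation}\label{eq:kelvin}
\begin{aligned}
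(\Delta_z-V_r)\Kel U&=\Kel\bigl(|y|^4(\Delta_y-\tilde V)U\bigr),\\
\partial_{z_i}\Kel U&=\Kel\bigl(|y|^2\partial_iU-2y_i\,y\cdot\nabla U-(d-2)y_iU\bigr).
\end{aligned}
\end{equation}
Let $\Theta=\{\theta\in\C^d:\theta\cdot\theta=0,\ |\theta|^2=2\}$. For $\theta\in\Theta$ put
\[
s=\theta\cdot y,\qquad k=\nabla_zs=|y|^2\theta-2sy.
\]
Thus $k$ is $|y|^2$ times the reflection of $\theta$ in the hyperplane $y^\perp$. Every entire function of $s$ is harmonic in $y$.

\begin{proposition}\label{prop:cgo}
There are integers $K\ge1$ and $m\ge\alpha+d$, depending only on $d$ and $\alpha$, with the following property. Let $\gamma\in\Gamma$, $x\in\Omega$ and $i\in\{1,\dots,d\}$. For all $\theta\in\Theta$ and $h\in(0,1]$ there is a solution $u$ of \eqref{eq:cond} with
\[
h\nabla_zu=e^{s/h}\bigl(|y|^dG(y,\theta,h)+R\bigr),
\]
such that:
\begin{enumerate}[(i)]
\item $G$ is of class $C^{d+3}$ on $\{|y|\le1\}\times\Theta\times[0,1]$, all its derivatives of order at most $d+3$ are $O(|y|^\alpha)$, and
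\[
G(y,\theta,0)=\gamma^{-1/2}|y|^{-2}s^mk_i^K\,k;
\]
\item $\norm{R}_{L^2(\Omega_z,dz)}\lesssim r^nh^{d+1}$;
\item $u$ has an extension to $\R^d$ with $\norm{u}_x\lesssim r^{(d-2)/2}e^{C/h}$;
\item with $H=\Kel(s^me^{s/h})$, one has on $\{|z|\ge1\}$
\[
|y|^dG=\gamma^{-1/2}e^{-s/h}h^{K+1}\nabla_z\partial_{z_i}^KH+O(r|z|^{-d-\alpha}).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: amplitudes.} Let $\A^l_m$ denote the class of functions $s^mb(y,\theta,h)$ with $b$ bounded in $C^l(\{|y|\le3\}\times\Theta\times[0,1])$, uniformly in $x$ and $\gamma$. Their derivatives of order at most $l$ are $O(|y|^{m-l})$.

Call $g(y)$ \emph{moderate of order $l$} if its derivatives up to order $l$ on $\{0<|y|\le3\}$ are continuous and $O(|y|^{-c})$, with an integer $c$ that depends only on $d$ and $\alpha$. Then $s^{c+l+1}g$ is bounded in $C^l$, so multiplication by $g$ maps $\A^l_m$ into $\A^l_{m-c-l-1}$. Powers of $|y|$, polynomials in $z$, and the functions $\gamma^{-1/2}$ and $\tilde V$ are moderate of order $n$.

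Since $\theta\cdot\theta=0$, we have $\Delta(s^mb)=s^m\Delta b+2ms^{m-1}\theta\cdot\nabla b$. Hence $\Delta$ maps $\A^l_m$ into $\A^{l-2}_{m-1}$. Fix a smooth cut-off $\chi$ supported in $\{|y|<3\}$ and equal to one on $\{|y|\le2\}$, and put
\[
I_\theta(s^mb)=\frac{s^m}{2\pi}\int_{\R^2}\frac{(\chi b)(y-t_1\re\theta-t_2\im\theta,\theta,h)}{t_1+it_2}\,dt.
\]
This Cauchy transform preserves $\A^l_m$. Because $\theta\cdot\nabla s=0$, it is a right inverse of $\theta\cdot\nabla$ on $\{|y|<2\}$.

Below we apply a bounded number of these operations. Each lowers the lower index by an amount that depends only on $d$ and $\alpha$. By starting from a large $m$ we can keep this index as large as we wish, and we omit it from the notation.

\emph{Step 2: expansion in $r$.} Taylor's formula at $x^*$ gives
\[
V_r(z)=\sum_{l<n}r^{l+2}P_l(z)+r^{n+2}E(z).
\]
Here $P_l$ is a homogeneous polynomial of degree $l$ with bounded coefficients, and $|\partial^\beta E|\lesssim|z|^{n-|\beta|}$ for $|\beta|\le n$. In particular, $E$ is moderate of order $n$.

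Let $\zeta=(\zeta_1,\dots,\zeta_d)$ be formal variables, and let $\mathcal R$ be the ring of polynomials in $z$, $1/\zeta_i$ and the quotients $\zeta_l/\zeta_i$. Write
\[
\Delta_z+2\zeta\cdot\nabla_z=2\zeta_i(\partial_i+Q),\qquad Q=\frac{1}{2\zeta_i}\Delta_z+\sum_{l\ne i}\frac{\zeta_l}{\zeta_i}\partial_l.
\]
Let $I$ denote integration in $z_i$ from $0$. On a monomial in $z$, the operator $QI$ strictly lowers the sum of the total degree and the degree in the variables other than $z_i$. So $(1+QI)^{-1}$ acts on each element of $\mathcal R$ as a finite series. Thus $(2\zeta_i)^{-1}I(1+QI)^{-1}$ is a right inverse of $\Delta_z+2\zeta\cdot\nabla_z$, and it maps $\mathcal R$ into $\zeta_i^{-1}\mathcal R$. Put $p_0=1$ and $p_1=0$, and use this inverse to solve
\[
(\Delta_z+2\zeta\cdot\nabla_z)p_j=\sum_{l\le j-2}P_l\,p_{j-2-l},\qquad 2\le j\le n+1.
\]
Choose $K=K(d,\alpha)$ so that all $\zeta_i^Kp_j$ are polynomials in $\zeta$. Let $L$ be the differential operator obtained from $\zeta_i^K\sum_jr^jp_j$ by replacing $\zeta$ with $\partial_z$, with the coefficients written on the left. Then $L=\partial_i^K+r^2L'$, where $L'$ has order at most $K-1$.

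Since $H$ is harmonic, $\Delta(p\,\partial^\beta H)=(\Delta p)\partial^\beta H+2\nabla p\cdot\nabla\partial^\beta H$ for every polynomial $p(z)$. The recursion therefore gives
\[
(\Delta_z-V_r)LH=r^{n+2}(L''-EL)H,
\]
where $L''$ has order at most $K$. The coefficients of $L'$ and $L''$ are polynomials in $z$ of bounded degree and with bounded coefficients.

By \eqref{eq:kelvin}, $(h\partial_z)^\beta H=\Kel(e^{s/h}a_\beta)$, where $a_\beta$ is $s^{m-|\beta|}$ times a polynomial in $(y,\theta,h)$, and $a_\beta=s^mk^\beta$ at $h=0$. Using Step 1, we conclude that $h^KLH=\Kel(e^{s/h}a^0)$ with
\[
a^0\in a_{Ke_i}+r^2h\,\A^n,\qquad(\Delta_y-\tilde V)(e^{s/h}a^0)=r^{n+2}e^{s/h}f_0,\qquad f_0\in\A^n.
\]

\emph{Step 3: expansion in $h$.} We have $e^{-s/h}(\Delta_y-\tilde V)e^{s/h}=2h^{-1}\theta\cdot\nabla+\Delta_y-\tilde V$. For $1\le l\le d+1$ define
\[
b_l=-\tfrac12I_\theta f_{l-1}\in\A^{n-2l+2},\qquad f_l=(\Delta_y-\tilde V)b_l\in\A^{n-2l}.
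\]
Put $a=a^0+r^{n+2}\sum_{l=1}^{d+1}h^lb_l$ and $v^0=\Kel(e^{s/h}a)$. By \eqref{eq:n},
\begin{equation}\label{eq:amp}
a\in a_{Ke_i}+r^2h\,\A^{d+4},\qquad f_{d+1}\in\A^{d+2}.
\end{equation}
The error terms telescope, so that on $\{|z|>1/2\}$
\[
(\Delta_z-V_r)v^0=F:=r^{n+2}h^{d+1}|z|^{-d-2}e^{s/h}f_{d+1}.
\]
Define $G$ by $h\nabla_z(\gamma^{-1/2}v^0)=e^{s/h}|y|^dG$. Then $G\in\A^{d+3}$, and (i) follows when $m$ is large. Statement (iv) follows from \eqref{eq:amp} and $\nabla_z\gamma^{-1/2}=O(r)$.

\emph{Step 4: the exact solution.} Extend $F$ by zero to $\{|z|\le1/2\}$. In the variable $X=rz$ we have $\re s/h=(r/h)\re\theta\cdot X/|X|^2$ and $\Delta_z-V_r=r^2(\Delta_X-V)$. Apply Lemma \ref{lem:carleman} in the ball $\{|X|<4\diam\Omega\}$. It gives $v^1$ with $(\Delta_z-V_r)v^1=-F$ and
\[
\|e^{-s/h}v^1\|_{L^2(dz)}\lesssim r^{-2}\|e^{-s/h}F\|_{L^2(dz)}\lesssim r^nh^{d+1}.
\]
Then $u=\gamma^{-1/2}(v^0+v^1)$ solves \eqref{eq:cond}. On balls of radius $h/4$ with centres in $\Omega_z$, the modulus of $e^{s/h}$ varies by a bounded factor. Caccioppoli's inequality on a cover by such balls with bounded overlap yields $\|e^{-s/h}h\nabla_zv^1\|_{L^2(\Omega_z)}\lesssim r^nh^{d+1}$. This proves (ii).

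Consider finally the region $|z|\ge3/4$, $|X|\le3\diam\Omega$. Interior regularity on balls of fixed size gives
\[
|\partial_z^\beta v^1|\lesssim r^ne^{C/h}\lesssim|z|^{-d-1}e^{C/h},\qquad|\beta|\le d.
\]
The bound $|z|^{-d-1}e^{C/h}$ also holds for the derivatives of $v^0$, because $m$ is large. Multiplying $u$ by a cut-off that is supported in this region and equals one on $\Omega$ proves (iii).
\end{proof}

We record two consequences. Let $u_1,u_2$ be such solutions for $\gamma_1,\gamma_2$, with arbitrary parameters $(i_j,\theta_j,h_j)$, and let $w=\gamma_1-\gamma_2$. By \eqref{eq:ale}, scaling and (iii),
\begin{equation}\label{eq:data}
\left|\int_{\Omega_z}w\,\nabla_zu_1\cdot\nabla_zu_2\,dz\right|\lesssim e^{C/h_1+C/h_2}\,\delta_x(\Lambda_{\gamma_1}-\Lambda_{\gamma_2}).
\end{equation}
Put $h=\max(h_1,h_2)$. By (i), (ii), the Cauchy--Schwarz inequality and \eqref{eq:n},
\begin{multline}\label{eq:rem}
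\int_{\Omega_z}|z|^\alpha\bigl(|y|^d|G_1||R_2|+|y|^d|G_2||R_1|+|R_1||R_2|\bigr)dz\\
\lesssim r^nh^{d+1}+r^{2n-\alpha}h^{2d+2}\lesssim rh^{d+1}.
\end{multline}

\section{Proofs}\label{app:proofs}

\subsection{Proofs of the results in Section \ref{gen}}

We start with the probabilistic statement.

\begin{proof}[Proof of Proposition \ref{prop:smre}]
A union bound gives
\[
\Prob(T(\eps)>q)\lesssim\sum_{j,j'\ge0}2^{(d-1)(j+j')}e^{-d(j+j')}e^{-q^2/2}\lesssim e^{-q^2/2}.
\]
Suppose that $T(\eps)\le q$. Then $\gamma^\dagger$ is feasible, and the feasible elements of $\Gamma$ form a compact set. So an SMRE exists, and each SMRE satisfies $J(\hat\gamma)\le J(\gamma^\dagger)\le M$. As both $\hat\gamma$ and $\gamma^\dagger$ are feasible, the form $B=\Lambda_{\hat\gamma}-\Lambda_{\gamma^\dagger}$ obeys
\begin{equation}\label{eq:coef}
|B(\psi_\mu,\psi_\nu)|\le2\sigma\Bigl(q+\sqrt{2d(|\mu|+|\nu|)}\Bigr)\norm{\psi_\mu}\norm{\psi_\nu}.
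\end{equation}

Let $\norm{v}_x\le1$. Its wavelet series converges in $C^1(\overline\Omega)$, so its trace is $\sum_\mu c_\mu\psi_\mu$, the sum running over the retained indices. Put $t=2^j\rho$. If $t\le1$ or $j=0$, then
\[
\sum_{|\mu|=j}|c_\mu|\lesssim2^{jd}\norm{v}_{L^1}\lesssim\rho^{(2-d)/2}t^d.
\]
Otherwise the vanishing moments give $|c_\mu|\lesssim\rho^{(2-d)/2}t^{-d}(1+|x_\mu-x|/\rho)^{-d-1}$, with any $x_\mu\in\partial\Omega\cap\operatorname{supp}\psi_\mu$. Summing along $\partial\Omega$, we get $\sum_{|\mu|=j}|c_\mu|\lesssim\rho^{(2-d)/2}t^{-1}$. Since $\norm{\psi_\mu}\lesssim(\rho/t)^{(d-1)/2}$, in both cases
\[
\sum_{|\mu|=j}|c_\mu|\norm{\psi_\mu}\lesssim\rho^{1/2}\min(t,1/t).
\]
The sum of $\min(t,1/t)$ over $j$ is $O(1)$, and the sum of $\sqrt j\min(t,1/t)$ is $O(\sqrt{\log(e+1/\rho)})$. Expanding both arguments of $B$ and using \eqref{eq:coef} completes the proof.
\end{proof}

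For Proposition \ref{prop:source} we use the coordinates of Appendix \ref{app:sol}. We extend $w=\gamma_1-\gamma_2$ by zero outside $\Omega$ and abbreviate $\delta_x=\delta_x(\Lambda_{\gamma_1}-\Lambda_{\gamma_2})$. Note that
\begin{equation}\label{eq:growth}
|w|\lesssim[w]_x|z|^\alpha=[w]_x|y|^{-\alpha}.
\end{equation}
The ball of radius $\rho/2$ about $x$ corresponds to a fixed neighbourhood of $y_0$. Fix a smooth $\chi_0(y)$ that is supported in this neighbourhood and equals one near $y_0$. Fix also a smooth $\varphi$ that is supported in $\{|\xi|\le2\}$ and equals one on $\{|\xi|\le1\}$. For $\tau\ge2$ define the local average
\[
S_\tau=(2\pi)^{-d}\iint\varphi(\xi/\tau)e^{i\xi\cdot(y-y_0)}\chi_0(y)w(y)\,dy\,d\xi.
\]
Its kernel is a Schwartz function with vanishing moments. Interpolation of derivatives on the ball of radius $\rho/2$ gives $\norm{\chi_0w}_{C^\alpha}\lesssim\rho^\alpha+[w]_x$ in the variable $y$. Hence
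\begin{equation}\label{eq:bias}
|S_\tau-w(x)|\lesssim\tau^{-\alpha}(\rho^\alpha+[w]_x).
\end{equation}
The next two lemmata treat the high and the low frequencies of $S_\tau$.

\begin{lemma}\label{lem:high}
For $\tau\ge2$ we have $|S_{2\tau}-S_\tau|\lesssim e^{C\tau}\delta_x+\tau^{-1}[w]_x$.
\end{lemma}

\begin{proof}
Write $\hat\xi=\xi/|\xi|$. Near a given direction $\hat\xi_0$ choose a smooth unit vector field $e(\hat\xi)\perp\hat\xi$ such that $y_0$ lies in the span of $\hat\xi_0$ and $e(\hat\xi_0)$. Put
\[
\theta_1=e(\hat\xi)+i\hat\xi,\qquad\theta_2=-e(\hat\xi)+i\hat\xi,\qquad h=2/|\xi|.
\]
Then $(\theta_1+\theta_2)/h=i\xi$ and $\theta_1\cdot\theta_2=-2$. At $\hat\xi_0$ we have $\theta_j\cdot y_0\ne0$, and we can choose $i_j$ with $k_{i_j}(y_0,\theta_j)\ne0$. Both properties persist on a closed cap about $\hat\xi_0$. Cover the sphere by the interiors of finitely many such caps, and let $\pi(\hat\xi)$ be one member of a subordinate smooth partition of unity. These choices do not depend on $x$.

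Let $u_j$ be the solution of Proposition \ref{prop:cgo} for $\gamma_j$ with parameters $(i_j,\theta_j,h)$, and put
\[
p(y,\hat\xi,h)=G_1(y,\theta_1,h)\cdot G_2(y,\theta_2,h).
\]
The derivatives of $p$ up to order $d+3$ are $O(|y|^\alpha)$. Since $k(y,\theta_1)\cdot k(y,\theta_2)=-2|y|^4$, part (i) of that proposition gives $|p(y_0,\hat\xi,0)|\gtrsim1$ on the cap. The product of the two exponentials is $e^{i\xi\cdot y}$, which has modulus one. Thus \eqref{eq:data}, \eqref{eq:rem} and \eqref{eq:growth} imply, for $\tau\le|\xi|\le4\tau$,
\begin{equation}\label{eq:onexi}
\left|\int e^{i\xi\cdot y}p(y,\hat\xi,h)w(y)\,dy\right|\lesssim e^{C\tau}\delta_x+\tau^{-d-1}[w]_x.
\end{equation}

The function $\varphi_1=\varphi(\cdot/2)-\varphi$ is supported in $\{1\le|\xi|\le4\}$. Multiply the integral in \eqref{eq:onexi} by $(2\pi)^{-d}\varphi_1(\xi/\tau)\pi(\hat\xi)e^{-i\xi\cdot y_0}/p(y_0,\hat\xi,0)$ and integrate over $\xi$. The result is $O(e^{C\tau}\delta_x+\tau^{-1}[w]_x)$. It differs from the contribution of $\pi$ to $S_{2\tau}-S_\tau$ by
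\begin{equation}\label{eq:diff}
(2\pi)^{-d}\iint e^{i\xi\cdot(y-y_0)}b(y,\xi)w(y)\,d\xi\,dy,
\end{equation}
where
\[
b(y,\xi)=\varphi_1(\xi/\tau)\pi(\hat\xi)\left(\frac{p(y,\hat\xi,2/|\xi|)}{p(y_0,\hat\xi,0)}-\chi_0(y)\right).
\]
As a function of $(y,\hat\xi,h)$, the bracket is $C^{d+3}$ with derivatives $O(|y|^\alpha)$. It vanishes identically in $\hat\xi$ at $y=y_0$, $h=0$. Moreover, $|\xi|\partial_\xi$ acts on it through derivatives in $\hat\xi$ and through $h\partial_h$. The mean value theorem therefore gives
\[
\tau^{|\beta|}|\partial_\xi^\beta b(y,\xi)|\lesssim|y|^\alpha\bigl(|y-y_0|+\tau^{-1}\bigr),\qquad|\beta|\le d+2,\quad|y|\le1.
\]
Integrating by parts $d+2$ times in $\xi$, we obtain
\[
\left|\int e^{i\xi\cdot(y-y_0)}b(y,\xi)\,d\xi\right|\lesssim\tau^{d-1}(1+\tau|y-y_0|)^{-d-1}|y|^\alpha.
\]
By \eqref{eq:growth}, the expression \eqref{eq:diff} is $O(\tau^{-1}[w]_x)$. Summing over the partition of unity proves the lemma.
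\end{proof}

\begin{lemma}\label{lem:low}
For each fixed $\tau\ge2$ there is a constant $C_\tau$ such that $|S_\tau|\le C_\tau\delta_x+\frac14[w]_x$ for all $x\in\Omega$ and $\gamma_1,\gamma_2\in\Gamma$.
\end{lemma}

\begin{proof}
Suppose not. Since $|S_\tau|\lesssim[w]_x$, there is a sequence of triples $(x,\gamma_1,\gamma_2)$ along which
\begin{equation}\label{eq:contra}
[w]_x>0,\qquad|S_\tau|\ge\tfrac14[w]_x,\qquad\delta_x/[w]_x\to0.
\end{equation}
We suppress the index of the sequence and pass to subsequences freely. It suffices to show that $w/[w]_x$ tends weakly to zero in the variable $z$, locally. Indeed, $S_\tau$ is the integral of $w$ against a fixed smooth function of $z$ with compact support, so this contradicts \eqref{eq:contra}.

\emph{Case 1: $r$ stays bounded away from zero.} We may assume that $x^*$, $r$, $O$ and the $\gamma_j$ converge, and that $w/[w]_x$ converges weakly-$*$ to some $f\in L^\infty(\Omega)$. Every fixed $g\in C_c^\infty(\R^d)$ has bounded norm $\norm{g}_x$, and $\delta_x\to0$. Hence the two limiting conductivities have the same Dirichlet-to-Neumann map. By uniqueness they equal one and the same $\gamma\in\Gamma$.

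Divide \eqref{eq:ale} by $[w]_x$, keeping the smooth boundary data fixed. The solutions converge strongly in $H^1$, so $\int_\Omega f\nabla u_1\cdot\nabla u_2=0$ for all solutions of the $\gamma$-equation with smooth data. By density this holds for all $H^1$ solutions. Lemma \ref{lem:linear} gives $f=0$.

\emph{Case 2: $r\to0$.} By \eqref{eq:growth} we may assume that $|z|^{-\alpha}w/[w]_x$ converges weakly-$*$ in $L^\infty(\R^d)$ to $|z|^{-\alpha}f$. The function $f$ vanishes for $|z|<1$. We may also assume that each $\gamma_j$ tends to a positive constant, locally uniformly in $z$.

Fix parameters $(i_j,\theta_j,h_j)$ and divide \eqref{eq:data} by $[w]_x$. By \eqref{eq:rem}, Proposition \ref{prop:cgo}(iv) and dominated convergence,
\[
\int f\,\nabla\partial_{i_1}^KH_1\cdot\nabla\partial_{i_2}^KH_2\,dz=0,\qquad H_j=\Kel\bigl((\theta_j\cdot y)^me^{\theta_j\cdot y/h_j}\bigr).
\]
Since $m\ge\alpha+d$, the integral is an entire function of $(1/h_1,1/h_2)$. All its Taylor coefficients vanish. So the identity also holds with $H_j=\Kel((\theta_j\cdot y)^{l_j})$ for any $l_1,l_2\ge m$.

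Let $\Hm_l$ be the space of complex homogeneous harmonic polynomials of degree $l$. We use three classical facts (see \cite{ABR}). The $\Hm_l$ are inequivalent irreducible representations of the orthogonal group; in particular $\Hm_l$ is spanned by the powers $(\theta\cdot y)^l$. Every polynomial is a sum of elements of the spaces $|y|^{2j}\Hm_l$. For $l\ge1$, the space $\Kel\Hm_l$ is spanned by the derivatives of order $l$ of the fundamental solution of $\Delta$.

A multi-index of length at least $m_1=m+dK$ has an entry of size at least $K$. By the third fact, the functions $\partial_i^K\Kel((\theta\cdot y)^{l-K})$ therefore span $\Kel\Hm_l$ when $l\ge m_1$. For harmonic functions, $2\nabla U_1\cdot\nabla U_2=\Delta(U_1U_2)$. It follows that
\begin{equation}\label{eq:poly}
\int f\,\Delta_z\bigl(|y|^{2(d-2)}P(y)\bigr)\,dz=0
\end{equation}
for all $P$ in the span $\mathcal P$ of products of two homogeneous harmonic polynomials of degrees at least $m_1$.

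The space $\mathcal P$ is invariant under the orthogonal group. With $s=y_1+iy_2$, it contains $s^{j+l}\bar s^{\,j}$ for all $j\ge m_1$ and $l\ge0$. On the unit sphere this polynomial is not orthogonal to $s^l\in\Hm_l$. By the first two facts, $\mathcal P\supset|y|^{2j}\Hm_l$. Hence $\mathcal P$ contains $|y|^{2m_1}$ times every polynomial.

Polynomials are dense in $C^2(\{|y|\le1\})$, and $2m_1>\alpha+d$. So \eqref{eq:poly} extends to $\int f\Delta\phi\,dz=0$ for all $\phi\in C_c^\infty(\R^d\setminus\{0\})$. Thus $f$ is harmonic in the connected set $\R^d\setminus\{0\}$. It vanishes for $|z|<1$, and therefore $f=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:source}]
Let $\tau_0\ge2$ be a constant, and let $\tau=2^l\tau_0$ with the smallest $l\ge0$ such that $\tau\ge N$. By \eqref{eq:bias} and Lemma \ref{lem:high}, summed over the frequencies $\tau_0,2\tau_0,\dots,\tau/2$,
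\[
|w(x)-S_{\tau_0}|\le Ce^{C\tau}\delta_x+C(\rho/N)^\alpha+C\tau_0^{-1}[w]_x,
\]
with $C$ independent of $\tau_0$. Fix $\tau_0\ge4C$ and apply Lemma \ref{lem:low} to $S_{\tau_0}$. Since $\tau\le\tau_0N$, this proves \eqref{eq:source}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $C$ be the constant in \eqref{eq:source}. Fix $N\ge1$ and $\eta>0$, and put
\[
W(\rho)=e^{CN}D(\rho)+(\rho/N)^\alpha+\eta,\qquad A=\sup_{x\in\Omega}\frac{|w(x)|}{W(\rho(x))}<\infty.
\]
The function $W$ is non-decreasing and satisfies $W(t\rho)\le t^\alpha W(\rho)$ for $t\ge1$. Since $\rho(x')\le\rho(x)+|x'-x|$, we obtain $[w]_x\le AW(\rho(x))$. Now \eqref{eq:source} gives $A\le C+A/2$. Letting $\eta\to0$, we find
\[
|w(x)|\le2C\bigl(e^{CN}D(\rho)+(\rho/N)^\alpha\bigr)\quad\text{for all $x\in\Omega$ and }N\ge1.
\]
For a given $x$ put $X=\rho^\alpha/D(\rho)$ and $N=\max\bigl(1,(2C)^{-1}\log(e+X)\bigr)$. Then $(\rho/N)^\alpha\lesssim\omega(\rho,D(\rho))$ and $e^{CN}D(\rho)\lesssim(e+X)^{1/2}D(\rho)$. The last expression is $O(D(\rho))$ if $X\le1$. If $X>1$, it is $O(\rho^\alpha X^{-1/2})$, and $X^{-1/2}\lesssim(\log(e+X))^{-\alpha}$.
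\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rates}]
The function $D(\rho)=Cq\sigma\rho\sqrt{\log(e+1/\rho)}$ is increasing and satisfies $D(t\rho)\le tD(\rho)$ for $t\ge1$. Combine Proposition \ref{prop:smre} with Theorem \ref{thm:local}, and use $\omega(\rho,C\delta)\lesssim\omega(\rho,\delta)$.
\end{proof}

\subsection{A Carleman estimate and linearised uniqueness}

Two auxiliary statements remain. The point of the first is that it is uniform in $\lambda$, up to the singularity of the weight.

\begin{lemma}\label{lem:carleman}
Let $B\subset\R^d$ be a ball centred at $0$, let $V\in L^\infty(B)$, and let $\phi(X)=\lambda\,e\cdot X/|X|^2$ with $|e|=1$ and $\lambda>0$. If $e^{-\phi}F\in L^2(B)$, then $(\Delta-V)v=F$ has a solution in $B\setminus\{0\}$ with
\[
\|e^{-\phi}v\|_{L^2(B)}\le C\|e^{-\phi}F\|_{L^2(B)}.
\]
The constant depends only on $d$, $B$ and an upper bound for $\norm{V}_\infty$.
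\end{lemma}

\begin{proof}
We may take $e=e_1$. By the Hahn--Banach theorem it suffices to prove
\begin{equation}\label{eq:carl}
\|e^\phi v\|_2\lesssim\|e^\phi(\Delta-V)v\|_2,\qquad v\in C_c^\infty(B\setminus\{0\}).
\end{equation}
Write $y=X/|X|^2$ and $v=|y|^{d-2}U(y)$, so that $\phi=\lambda y_1$.

\emph{Large $\lambda$.} Put $g=e^{\lambda y_1}U$ and $f=e^{\lambda y_1}\Delta U$. A Fourier transform in $(y_2,\dots,y_d)$, with dual variable $\xi'$, gives
\[
\hat f=(\partial_1-\lambda-|\xi'|)(\partial_1-\lambda+|\xi'|)\hat g.
\]
A compactly supported function $b$ of one variable satisfies $\norm{b}_\infty\le\norm{b'-tb}_1$ and $|t|\norm{b}_1\le\norm{b'-tb}_1$ for all real $t$. Hence $\sup_{y_1}|\hat g|\le\lambda^{-1}\int|\hat f|\,dy_1$. The Cauchy--Schwarz inequality and Plancherel's theorem give
\[
\|(1+y_1^2)^{-1/2}g\|_2\le\pi\lambda^{-1}\|(1+y_1^2)^{1/2}f\|_2.
\]
On the support of $g$ we have $(1+y_1^2)^{1/2}\lesssim|y|$. Returning to the variable $X$, we obtain $\||X|^{-1}e^\phi v\|_2\lesssim\lambda^{-1}\||X|e^\phi\Delta v\|_2$. For $\lambda$ larger than a constant $\lambda_0$ the potential can be absorbed, and \eqref{eq:carl} follows.

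\emph{Bounded $\lambda$.} We claim that, uniformly in $\lambda$,
\begin{equation}\label{eq:krs}
\|e^\phi v\|_{p'}\lesssim\|e^\phi\Delta v\|_p,
\end{equation}
where $p=2d/(d+2)$ if $d\ge3$, $p=4/3$ if $d=2$, and $p'$ is the conjugate exponent. For $d\ge3$, Kenig, Ruiz and Sogge \cite{KRS} proved $\|e^{\lambda y_1}U\|_{p'}\le C_d\|e^{\lambda y_1}\Delta U\|_p$ for all $U\in C_c^\infty(\R^d)$ and all real $\lambda$. The Kelvin transform turns this into \eqref{eq:krs}. For $d=2$, the weight $e^\phi$ is the modulus of a holomorphic function $\Phi$ on the punctured plane. The Hardy--Littlewood--Sobolev inequality, used twice, gives
\[
\|\Phi v\|_4\lesssim\|\Phi\bar\partial v\|_{4/3}\lesssim\|\bar\Phi\bar\partial v\|_4\lesssim\|\bar\Phi\partial\bar\partial v\|_{4/3}.
\]

By H\"older's inequality, the part of $V$ in a sufficiently small ball $\{|X|<r_0\}$ can be absorbed in \eqref{eq:krs}. Outside this ball the weight is bounded above and below when $\lambda\le\lambda_0$. Thus
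\[
\|e^\phi v\|_{p'}\lesssim\|e^\phi(\Delta-V)v\|_2+\norm{v}_{L^2(|X|>r_0)}.
\]
If \eqref{eq:carl} failed for $\lambda\le\lambda_0$, there would be a sequence $(v,V,\lambda)$ with $\|e^\phi v\|_{p'}=1$ and $\|e^\phi(\Delta-V)v\|_2\to0$. Along it, $\norm{v}_{L^2(|X|>r_0)}$ stays away from zero and $v$ is bounded in $H^2_{\mathrm{loc}}(\R^d\setminus\{0\})$. A subsequence converges in $L^2_{\mathrm{loc}}$ to a non-zero solution of a Schr\"odinger equation with bounded potential in $\R^d\setminus\{0\}$. This solution vanishes outside $B$, which contradicts unique continuation.
\end{proof}

The second statement is the injectivity of the linearised problem. It follows from the methods of \cite{SU87} and \cite{Buk}. We give the argument because the perturbation is only bounded.

\begin{lemma}\label{lem:linear}
Let $\gamma\in\Gamma$ and $f\in L^\infty(\Omega)$. If $\int_\Omega f\nabla u_1\cdot\nabla u_2=0$ for all $H^1$ solutions $u_1,u_2$ of \eqref{eq:cond}, then $f=0$.
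\end{lemma}

\begin{proof}
Extend $f$ by zero, and let $B$ be an open ball containing $\overline\Omega$ and the support of $V$. Solutions satisfy $2\gamma\nabla u_1\cdot\nabla u_2=\diw(\gamma\nabla(u_1u_2))$. So the compactly supported distribution
\[
F=\gamma^{-1}\diw(\gamma\nabla(f/\gamma))\in H^{-2}(\R^d)
\]
annihilates $v_1v_2$ whenever $(\Delta-V)v_j=0$ in $B$. It suffices to show that $F=0$. Indeed, testing $\gamma F$ with an $H^2(B)$ solution $\phi$ of $\diw(\gamma\nabla\phi)=\bar f$ then gives $\int|f|^2/\gamma=0$.

For $\zeta\in\C^d$ with $\zeta\cdot\zeta=0$ and $|\zeta|$ large, there are solutions $e^{\zeta\cdot x}(1+\psi)$ with $\norm{\psi}_{H^{d+2}(B)}\lesssim|\zeta|^{-1}$ \cite{SU87,Hae}. They are given by a Neumann series. The periodic inverse of $\Delta+2\zeta\cdot\nabla$ in \cite{Hae} is a Fourier multiplier of norm $O(|\zeta|^{-1})$ for every $d\ge2$, and $V\in C^{d+2}$. If $d\ge3$, then for each $\xi\in\R^d$ we can take $\zeta_1+\zeta_2=-i\xi$ with $|\zeta_j|\to\infty$. This gives $\hat F(\xi)=0$.

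Let $d=2$. For large $|\xi|$ the choice $\zeta_{1,2}=(-i\xi\pm\xi^\perp)/2$ gives
\[
|\hat F(\xi)|^2\lesssim|\xi|^{-2}\|e^{-i\xi\cdot x}F\|_{H^{-4}}^2\asymp|\xi|^{-2}\int(1+|\xi'|)^{-8}|\hat F(\xi+\xi')|^2\,d\xi'.
\]
Thus $F\in H^t$ implies $F\in H^{t+1}$ for $|t|\le2$. Hence $F\in H^3$, so that $F\in W^{1,4}$ and $\hat F\in L^1$.

Now let $\zeta$ be the complex coordinate centred at any point of $B$, and put $\phi=\tau(\zeta^2+\bar\zeta^2)$ with $\tau$ large. Let $\partial^{-1}$ and $\bar\partial^{-1}$ be the Cauchy transforms. For $g\in W^{1,4}$ with compact support in $B$ we claim that
\begin{equation}\label{eq:osc}
\|\partial^{-1}(e^{i\phi}g)\|_{L^4}+\|\bar\partial^{-1}(e^{i\phi}g)\|_{L^4}\lesssim\tau^{-3/4}\norm{g}_{W^{1,4}}.
\end{equation}
Both transforms map $L^{4/3}$ to $L^4$. Split $g=g_0+g_1$ by a smooth cut-off at $|\zeta|\asymp\tau^{-1/2}$, where $g_0$ is the inner part. Then $\norm{g_0}_{4/3}\lesssim\tau^{-3/4}\norm{g}_\infty$. For the outer part,
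\[
2i\tau e^{i\phi}g_1=\partial(e^{i\phi}g_1/\zeta)-e^{i\phi}\partial(g_1/\zeta),\qquad\|g_1/\zeta\|_4+\|\partial(g_1/\zeta)\|_{4/3}\lesssim\tau^{1/4}\norm{g}_{W^{1,4}}.
\]
This proves the bound for $\partial^{-1}$, and the other one is symmetric.

By \eqref{eq:osc} and the Calder\'on--Zygmund inequality, the equation
\[
\psi_1=\tfrac14\bar\partial^{-1}\Bigl(\mathbf 1_Be^{-i\phi}\partial^{-1}\bigl(e^{i\phi}V(1+\psi_1)\bigr)\Bigr)
\]
has a solution with $\norm{\psi_1}_{W^{1,4}(B)}\lesssim\tau^{-3/4}$. Then $v_1=e^{i\tau\zeta^2}(1+\psi_1)$ solves $(\Delta-V)v_1=0$ in $B$. Exchanging $\partial$ and $\bar\partial$ gives a second solution $v_2=e^{i\tau\bar\zeta^2}(1+\psi_2)$. Moving the outer Cauchy transform onto $e^{i\phi}F$ and using \eqref{eq:osc} twice, we find $\int e^{i\phi}F\psi_j=O(\tau^{-3/2})$. Also $\int e^{i\phi}F\psi_1\psi_2=O(\tau^{-3/2})$. Since $\int Fv_1v_2=0$, it follows that $\tau\int e^{i\phi}F\to0$. On the other hand, $\hat F\in L^1$ implies that $(2\tau/\pi)\int e^{i\phi}F$ tends to the value of $F$ at $\zeta=0$. The centre was arbitrary, so $F=0$.
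\end{proof}

\end{document}
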